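\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Fork}{\mathbf{Fork}}
\newcommand{\Gap}{\mathbf{Gap}}

\title{Stationary \textsc{dla} forests in $\Z^d$:\\ construction and finiteness of the trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Stationary diffusion limited aggregation grows a forest from an infinite flat seed. It was constructed in the plane by Procaccia, Ye and Zhang, who conjectured that all its trees are finite. We prove that the process exists, is unique and is mixing in every dimension $d\geq 3$. This follows from a stabilization result (Theorem~\ref{thm:stab}), obtained by turning the spread of discrepancies into descending chains of a percolation model. We then prove that almost surely every tree stops growing (Theorem~\ref{thm:finite}). The proofs also apply when $d=2$.
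\end{abstract}

\section{Introduction}

In Diffusion Limited Aggregation (\textsc{dla}), introduced by Witten and Sander \cite{WS}, random walks come from infinity one at a time and stick to the aggregate where they first meet it. Rigorous results are scarce; see Kesten's growth bound \cite{K} and the recent account in \cite{DJ}. Meakin \cite{Me} simulated deposition on fibers and surfaces, where the seed is a long line or a large plane. The deposit is then a forest whose trees compete for the incoming particles.

The translation invariant version of this experiment has so far been defined in dimension two. Procaccia and Zhang \cite{PZ} introduced the \emph{stationary harmonic measure} of the half-plane. Procaccia, Ye and Zhang \cite{PYZ} used it to construct an ergodic process growing from a full line, called \emph{stationary \textsc{dla}}, and conjectured that each of its trees stops growing. Mu, Procaccia and Zhang \cite{MPZ} identified this process as the local limit of \textsc{dla} started from a long segment.

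In this paper we construct stationary \textsc{dla} in every dimension and prove that its trees are finite. To our knowledge, neither statement was known for any $d\geq3$, including the physical case of a plane in $\Z^3$. The construction rests on an idea that Chenavier, Coupier, Penner and Rousselle \cite{CCPR} developed for \emph{internal} \textsc{dla}. A failure of stabilization produces a chain in a percolation model, and the times along this chain are decreasing.

\subsection*{Construction of the finite-volume DLA forests}

Let $d\geq2$. The \emph{height} $h(x)$ of $x\in\Z^d$ is its first coordinate, and $\|\cdot\|$ is the supremum norm. Set
\[
\HH:=\{h\geq0\},\qquad \cH:=\{h=0\},\qquad \cH_M:=\{z\in\cH:\|z\|\leq M\}.
\]
For $h(y)\geq1$, let $\hat P_y$ be the law of the simple random walk from $y$ conditioned to avoid $\cH$. This transient chain jumps from $x$ to a neighbor $x'$ with probability $h(x')/(2d\,h(x))$. A \emph{trajectory with source} $z\in\cH$ is a path $w$ with $w(0)=z$ and $(w(n))_{n\geq1}$ distributed according to $\hat P_{z+(1,0,\dots,0)}$. Let $\mu$ be the sum over $z\in\cH$ of the laws of these paths.

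Our random input is a Poisson process $\omega$ with intensity $\lambda:=\mu(dw)\,dt$ on pairs $(w,t)$, $t>0$. Its points are called \emph{particles}. Thus each source carries a rate one clock, with an independent trajectory for each ring. We write $\omega_M$ for the set of particles with source in $\cH_M$.

The particle $(w,t)$ runs through $w$ \emph{backwards}, coming from infinity, at time $t$. It sticks when it is about to step on the aggregate. Formally, let $\xi$ be a set of particles with distinct times. A \emph{forest driven by} $\xi$ assigns directed edges $(x,y)$ to some particles of $\xi$. We then say that the particle \emph{creates} $(x,y)$ and \emph{adds} $y$, and that $x$ is the \emph{parent} of $y$. Let $A_t$ (resp.\ $A_{t-}$) be the union of $\cH$ and the sites added at times $\leq t$ (resp.\ $<t$). We require two properties.
\begin{itemize}
\item[(F1)] A particle $(w,t)\in\xi$ creates an edge if and only if $w$ visits $A_{t-}$ finitely often. This edge is $(w(n),w(n+1))$, where $n$ is the index of the last visit.
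\item[(F2)] Every added site is joined to $\cH$ by a finite line of ancestors.
\end{itemize}
The number of edges of this line is the \emph{depth} of the site, and its endpoint in $\cH$ is the \emph{root}. A \emph{tree} consists of all sites with a given root. Each site counts as one of its own descendants.

The set $\omega_M$ has finitely many particles in each bounded time interval. By induction it drives a unique forest $(\cF_t[M])_{t\geq0}$, in which every particle creates an edge. For $\omega$ itself there is no first particle, so neither existence nor uniqueness is clear.

For $\cH\subset A\subset\HH$ and $h(y)\geq1$, put
\[
u_A(y):=h(y)\,\hat P_y(\text{the walk never visits }A).
\]
If $x\in A$ is a neighbor of $y$, this is the stationary harmonic measure of the edge $(x,y)$, defined as in \cite{PZ,PYZ}; see the Appendix. As in those papers, we work with this edge version of \textsc{dla} throughout.

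\subsection*{Chains of changes}

The forests $\cF_t[M]$ are not monotone in $M$, and neither are their vertex sets. An extra particle adds an extra site. This site may catch a later particle, which then adds different sites to the two forests. Each of those sites may catch further particles, and so on. Following \cite{CCPR}, we call such a succession a \emph{chain of changes}.

\subsection*{Main results}

\begin{theorem}[Stabilization and uniqueness]\label{thm:stab}
Let $d\geq2$.
\begin{enumerate}
\item Almost surely, every subset of $\omega$ drives at most one forest, and $\omega$ drives a forest $(\cF_t)_{t\geq0}$ in which every particle creates an edge.
\item Let $T>0$ and let $K\subset\HH\setminus\cH$ be finite. There are a random integer $M_0$ and a constant $C=C(d,T,K)$ with
\[
\PP(M_0>M)\leq C/M\qquad(M\geq1)
\]
such that the following holds almost surely. If $\omega_{M_0}\subset\xi\subset\omega$ and $\xi$ drives a forest, then each particle of $\omega$ which visits $K$ and has time at most $T$ belongs to $\xi$, and creates the same edge in that forest as in $\cF$.
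\end{enumerate}
In particular, $\cF_t[M]$ and $\cF_t$ coincide on $K$ for all $t\leq T$ and $M\geq M_0$.
\end{theorem}

We call $(\cF_t)$ the \emph{stationary \textsc{dla} forest} and set $\cF_\infty:=\bigcup_t\cF_t$. The next result shows that it has the required dynamics. For an edge $e=(x,y)$ with $h(y)\geq1$, let
\[
r_e(t):=\one_{x\in A_{t-}}\,u_{A_{t-}}(y).
\]

\begin{theorem}\label{thm:prop}
Let $d\geq2$.
\begin{enumerate}
\item The process $(\cF_t)$ is Markov, and $\one_{e\in\cF_t}-\int_0^tr_e(s)\,ds$ is a martingale for each $e$.
\item Consider an increasing right-continuous process of forests, started from $\cH$ and satisfying {\rm(F2)}, in which no two edges appear simultaneously. If it has the martingale property of item 1, then it has the law of $(\cF_t)$.
\item The law of $(\cF_t)_{t\geq0}$ is invariant and mixing, hence ergodic, under the translations of $\cH$.
\item The expected number of edges in the tree of the origin at time $t$ equals $t$.
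\end{enumerate}
\end{theorem}

For $d=2$ we recover the process of \cite{PYZ}; see the end of Section~\ref{sec:prop}. By item 4, the final size of a tree has infinite mean. Nevertheless, we have the following.

\begin{theorem}[Finiteness of the trees]\label{thm:finite}
Let $d\geq2$. Almost surely, all the trees of $\cF_\infty$ are finite.
\end{theorem}

\subsection*{Strategy of the proofs}

If two forests disagree, we trace the disagreement back in time and obtain a chain of particles with decreasing times. Consecutive particles meet at an occupied site, and we enclose this site in a box whose size is comparable to its depth. A large box must contain a branch that grew unusually fast. This makes large boxes rare, while the order of the times contributes a factor $1/n!$ for a chain of length $n$. Together, these two facts give Theorem~\ref{thm:stab}.

For Theorem~\ref{thm:finite}, suppose that infinite trees exist. At every height, two of them come close to each other with probability bounded below. We cut a long branch off one tree and graft it onto the other, by deleting and inserting boundedly many particles. The graft is grown late, and is fed by particles that travel down along the branch itself. The uniqueness in Theorem~\ref{thm:stab} guarantees that the operation starts no chain of changes. Grafting thus shows that sites carrying two large branches are frequent, which contradicts a counting argument in the style of Burton and Keane \cite{BK}.

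\subsection*{Why do the earlier proofs not extend?}

The proof in \cite{PYZ} compares two seeds which differ by two sites, and uses the planar bound $C\sqrt{h}$ on the harmonic measure. For $d\geq3$, the sets $\cH_M$ and $\cH_{M+1}$ differ by order $M^{d-2}$ sites, and we only use the bound $u_A\leq h$.

In \cite{CCPR}, each particle is replaced by a ball containing the relevant part of its path. The radii have all their moments, so the multiscale method of \cite{G} applies. An external particle, however, can pass just above $\cH$ at distance $r$ or more from its source with probability of order $1/r$. The radii would then have infinite mean. For this reason we record only the boxes that a particle visits, and we count chains directly.

\subsection*{Comparison with other work}

Finiteness of the trees is known for stretched internal \textsc{dla} \cite{BKP}, for the stationary Eden model \cite{AP} and for the stationary Hastings--Levitov model \cite{BPT}. The last model is built from planar conformal maps, and the harmonic measure of a tree is a martingale there. We use no such martingale.

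Several of our tools have precedents. The process $\omega$ is a half-space analogue of random interlacements \cite{Sz}. Reversed walks appear in Martineau's infinite-volume construction of planar \emph{directed} \textsc{dla} \cite{Ma}. Our bound on fast branches is a path count of the kind used in \cite{K,PZ}. Factorial bounds for descending chains are classical \cite{DL}.

\subsection*{Organization of the paper}

Section~\ref{sec:traj} collects facts about $\mu$. Section~\ref{sec:chains} introduces the percolation model and proves Theorem~\ref{thm:stab}. Theorems~\ref{thm:prop} and~\ref{thm:finite} are proved in Sections~\ref{sec:prop} and~\ref{sec:finite}. The random walk computations are in the Appendix.

\section{The measure on trajectories}\label{sec:traj}

For $\cH\subset A\subset\HH$ and an edge $e=(x,y)$ with $x\in A$ and $h(y)\geq1$, let $\Gamma(A,e)$ be the set of trajectories whose last exit from $A$ is through $e$. We set $\Gamma(A,e):=\emptyset$ if $x\notin A$.

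\begin{lemma}\label{lem:exit}
If $x\in A$, then $\mu(\Gamma(A,e))=u_A(y)$. Under $\mu(\,\cdot\mid\Gamma(A,e))$, the part of $w$ up to this last exit, read backwards, is a simple random walk from $x$ stopped on $\cH$. Moreover, $\mu(w\text{ visits }y)\leq2d\,h(y)$ whenever $h(y)\geq1$.
\end{lemma}

\begin{proof}
Take a nearest-neighbor path with $x_0\in\cH$ and $x_1,\dots,x_{n+1}=y$ of positive height. The transition probabilities telescope, so for every event $E$,
\begin{equation}\label{eq:path}
\mu\big(w(i)=x_i\text{ for }i\leq n+1,\ w(n+1+\cdot)\in E\big)=(2d)^{-n}\,h(y)\,\hat P_y(E).
\end{equation}
Here $(2d)^{-n}$ is the probability that simple random walk from $x_n$ follows $x_{n-1},\dots,x_0$. These probabilities sum to one over all paths with $x_n=x$. Taking for $E$ the event of avoiding $A$ gives the first two claims. Taking $E$ trivial and summing over the $2d$ neighbors $x$ of $y$ gives the third.
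\end{proof}

In particular, each site is almost surely visited by finitely many particles in any bounded time interval.

For $k\geq0$ and $a\in\Z^{d-1}$, the \emph{box of scale $k$ and index $a$} is
\[
Q=\llbracket1,2^{k+1}\rrbracket\times\big(2^ka+\llbracket-2^{k+1},3\cdot2^k-1\rrbracket^{d-1}\big).
\]
Its \emph{anchor} is $v(Q):=(0,2^ka)$. A site lies in at most $5^{d-1}$ boxes of each scale. Distinct boxes of the same scale are disjoint if their indices are congruent modulo $5$. Every trajectory visits the box of scale $0$ anchored at its source. Set
\[
\kappa(Q,Q'):=\mu(w\text{ visits }Q\text{ and }Q').
\]

\begin{lemma}\label{lem:kernel}
There is $C=C(d)$ such that, for every box $Q$ of scale $k$, every $k'\geq0$ and every $r\geq0$,
\[
\sum_{\substack{Q'\text{ of scale }k'\\ \|v(Q')-v(Q)\|\geq r}}\kappa(Q,Q')\leq\frac{C\,2^{(d+4)(k+k')}}{1+r}.
\]
\end{lemma}

The proof is in the Appendix. We shall also use the Mecke formula \cite[Theorem 4.4]{LP}: for measurable $f\geq0$,
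\[
\EE\sum_{p_1,\dots,p_n\in\omega\text{ distinct}}f(\omega,p_1,\dots,p_n)=\int\EE f(\omega\cup\{p_1,\dots,p_n\},p_1,\dots,p_n)\,\lambda^n(dp).
\]

\section{From chains of changes to a percolation model}\label{sec:chains}

Fix $T>0$. In this section all particles have times at most $T$, and constants may depend on $d$ and $T$.

\subsection{Deep sites produce ladders}

Put $\delta:=(16e^3d^2)^{-1}$, $\theta:=4d\delta<1$ and $J:=\lceil T/\delta\rceil$. The intervals $((j-1)\delta,j\delta]$, $1\leq j\leq J$, are called \emph{slices}. A \emph{ladder} in a box $Q$ of scale $k$ consists of
\begin{itemize}
\item a nearest-neighbor path $y_1,\dots,y_\ell$ in $Q$, with $\ell\geq2^{k-J}$ and all heights at most $2\ell$;
\item particles $q_1,\dots,q_\ell$ of $\omega$, with increasing times in a single slice, such that $q_i$ visits $y_i$.
\end{itemize}

\begin{lemma}\label{lem:ladder}
Consider a forest driven by a subset of $\omega$, and a site $y$ added by time $T$ at depth $n\in[2^k,2^{k+1})$. Some box of scale $k$ contains $y$ and a ladder in which each $q_i$ is the particle that adds $y_i$ to this forest.
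\end{lemma}

\begin{proof}
Let $x_0\in\cH,x_1,\dots,x_n=y$ be the ancestral line. Choose the box $Q$ of scale $k$ with $x_0\in v(Q)+\{0\}\times\llbracket0,2^k-1\rrbracket^{d-1}$. It contains $x_1,\dots,x_n$.

Let $n_j$ be the number of these $n$ sites added by time $j\delta$, so that $n_0=0$ and $n_J=n$. Let $j\in\llbracket1,J\rrbracket$ be the largest index with $n_j\geq2n_{j-1}$; the index $1$ has this property. Then $n\leq2^{J-1}n_j$. The sites $x_i$ with $n_{j-1}<i\leq n_j$ are added in order during one slice. Their number is $\ell\geq n_j/2\geq2^{k-J}$, and their heights are at most $n_j\leq2\ell$.
\end{proof}

We will need to ignore some steps of a ladder, at a price $\theta$ for each. Define
\[
\varphi(Q):=J\sum_{\ell\geq2^{k-J}}|Q|\,(2d)^\ell\sum_{f=0}^\ell\binom{\ell}{f}\,\theta^{\ell-f}\,\frac{(4d\ell\delta)^f}{f!}.
\]
By Lemma~\ref{lem:exit}, the last fraction bounds the expected number of $f$-tuples of particles which have increasing times in a given slice and visit $f$ given sites of height at most $2\ell$. Since $\ell^f/f!\leq e^\ell$, the inner sum is at most $(2e\theta)^\ell$. As $4de\theta=e^{-2}$, we obtain
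\begin{equation}\label{eq:phi}
\varphi(Q)\leq J|Q|\sum_{\ell\geq2^{k-J}}e^{-2\ell}\leq C\exp(-c\,2^k).
\end{equation}
The terms with $f=\ell$ show that $\varphi(Q)$ bounds the probability that $Q$ contains a ladder. By the Borel--Cantelli lemma, each site almost surely lies in finitely many boxes that contain a ladder. Lemma~\ref{lem:ladder} then gives:
\begin{equation}\label{eq:depth}
\text{a.s., the depth of each site in $\cF_T[M]$ is bounded uniformly in $M$.}
\end{equation}

\subsection{Descending chains}

Fix a box $Q_0$. A \emph{descending chain of length $n$ from $Q_0$} consists of particles $p_1,\dots,p_n\in\omega$ and boxes $Q_1,\dots,Q_n$, of scales $k_1,\dots,k_n$, with the following properties.
\begin{itemize}
\item[(C1)] The times of $p_1,\dots,p_n$ are strictly decreasing, and $p_i$ visits $Q_{i-1}$ and $Q_i$.
\item[(C2)] $Q_n$ is the box of scale $0$ anchored at the source of $p_n$.
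\item[(C3)] There are a set $I\subset\llbracket1,n-1\rrbracket$ and a ladder in each $Q_i$, $i\in I$, such that no two of these ladders share a particle and
\[
\sum_{i\in I}2^{k_i}\geq\frac1{8\cdot5^{d-1}}\sum_{i=1}^{n-1}2^{k_i/2}.
\]
\end{itemize}
This definition involves only $\omega$, and no forest.

Now consider two forests, driven by subsets $\xi$ and $\xi'$ of $\omega$. A particle is \emph{faulty} if it belongs to $\xi\triangle\xi'$, or if it belongs to both sets and has different outcomes in the two forests.

\begin{proposition}\label{prop:chain}
Almost surely, the following holds for all such pairs of forests. If a faulty particle visits $Q_0$, then either there are descending chains of every length from $Q_0$, or there is one whose last particle belongs to $\xi\triangle\xi'$.
\end{proposition}

\begin{proof}
Let $p_1$ be a faulty particle visiting $Q_0$. Given a faulty particle $p_i=(w,t)$, we stop if $p_i\in\xi\triangle\xi'$. Otherwise, by (F1), $w$ visits a site $y$ which is occupied before time $t$ in exactly one of the two forests. Let $p_{i+1}$ be the particle that adds $y$ to that forest. It is earlier than $p_i$, it visits $y$, and it is faulty. Let $Q_i\ni y$ be the box given by Lemma~\ref{lem:ladder} for that forest.

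We obtain a finite or infinite sequence $p_1,Q_1,p_2,Q_2,\dots$ satisfying (C1). Each box occurs finitely often in it, because finitely many particles visit a box. We erase loops: on reaching a box $Q_i$ with $i\geq1$, we jump to its last occurrence $Q_j$ and continue with $p_{j+1}$. This preserves (C1) and makes $Q_1,Q_2,\dots$ distinct. An infinite sequence stays infinite, and a finite one keeps its last particle.

Keep the first $n$ particles, or all of them in the finite case, and redefine $Q_n$ by (C2). It remains to check (C3). Let $N_k$ be the number of boxes of scale $k$ among $Q_1,\dots,Q_{n-1}$, and choose $k$ maximizing $N_k2^k$. Then
\[
\sum_{i<n}2^{k_i/2}=\sum_{j\geq0}N_j2^j\,2^{-j/2}\leq4N_k2^k.
\]
At least $N_k/(2\cdot5^{d-1})$ of the boxes of scale $k$ come from the same forest and have congruent indices modulo $5$. Let $I$ index these boxes. They are pairwise disjoint, and a particle adds at most one site to a given forest. Hence their ladders share no particle.
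\end{proof}

\begin{proposition}\label{prop:count}
There is $C=C(d,T,Q_0)$ such that, for all $n,M\geq1$,
\begin{align}
\PP(\text{there is a descending chain of length $n$ from }Q_0)&\leq C^n/n!,\label{eq:long}\\
\PP(\text{some descending chain from $Q_0$ has its last particle outside }\omega_M)&\leq C/M.\label{eq:far}
\end{align}
\end{proposition}

\begin{proof}
Fix $Q_1,\dots,Q_n$ and $I$ for which $k_n=0$ and the inequality in (C3) holds. Call a step of a ladder \emph{borrowed} if its particle is one of $p_1,\dots,p_n$. The ladders share no particle, so the total number $b$ of borrowed steps is at most $n$. Hence $1\leq\theta^{-n}\theta^b$.

We sum over the slices, the paths and the sets of borrowed steps, and we drop all conditions on the borrowed steps. The particles $p_i$ and those of the remaining steps are all distinct. By the Mecke formula, the probability of a chain with these boxes and this set $I$ is at most
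\[
\frac{T^n}{n!}\,\prod_{i=1}^n\kappa(Q_{i-1},Q_i)\;\theta^{-n}\prod_{i\in I}\varphi(Q_i).
\]
We apply \eqref{eq:phi} and (C3), and sum over the at most $2^n$ sets $I$. The probability of a chain with the given boxes is then at most
\begin{equation}\label{eq:boxes}
\frac{C^n}{n!}\prod_{i=1}^n\kappa(Q_{i-1},Q_i)\exp(-c'2^{k_i/2}).
\end{equation}
For fixed scales, sum over $Q_n,Q_{n-1},\dots,Q_1$ in this order, using Lemma~\ref{lem:kernel} with $r=0$. Since $\sum_k2^{2(d+4)k}\exp(-c'2^{k/2})<\infty$, summing over the scales gives \eqref{eq:long}.

For \eqref{eq:far} we may assume $M\geq2\|v(Q_0)\|$. If $v(Q_n)\notin\cH_M$, then $\|v(Q_i)-v(Q_{i-1})\|\geq M/(2n)$ for some $i$. We sum \eqref{eq:boxes} as before, but take $r=M/(2n)$ at step $i$. Summing also over $i$ and $n$ gives the bound $M^{-1}\sum_n2n^2C^n/n!$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:stab}}

By \eqref{eq:long}, almost surely, for every integer $T$ and every box $Q_0$, the descending chains from $Q_0$ have bounded length. If two different forests were driven by the same $\xi\subset\omega$, some faulty particle would visit some box. This contradicts Proposition~\ref{prop:chain}, since $\xi\triangle\xi$ is empty. Uniqueness follows.

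Given $T$ and $K$, choose $Q_0\supset K$. Let $M_0$ be the least $M$ such that every descending chain from $Q_0$ has its last particle in $\omega_M$. The tail bound is \eqref{eq:far}. A particle visiting $Q_0$ is a chain of length one, so it lies in $\omega_{M_0}$. By Proposition~\ref{prop:chain}, it is not faulty for any two forests driven by sets containing $\omega_{M_0}$. This proves item 2, once we know that $\omega$ drives a forest.

To see this, apply the last conclusion to the forests $\cF[M]$, for all boxes and all integers $T$. The edge created by each particle is eventually constant in $M$, and we assign it this limiting edge. For each site, the particle (if any) that adds it by time $T$ is also eventually constant. So $A_{t-}[M]$ converges site by site to the set $A_{t-}$ of the limiting assignment.

If $(w,t)$ receives the edge $(w(n),w(n+1))$, then for all large $M$ we have $w(n)\in A_{t-}[M]$ and $w(j)\notin A_{t-}[M]$ for every $j>n$. These relations pass to the limit, which gives (F1). Property (F2) follows from \eqref{eq:depth}. \qed

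\medskip\noindent\textbf{Conclusion.} Call a configuration \emph{regular} if its times are distinct and it satisfies item 1 of Theorem~\ref{thm:stab}, with $\cF$ equal to the limit of the finite-volume forests. Then $\omega$ is almost surely regular, and $\cF$ is a measurable function of $\omega$. By the Mecke formula, $\omega\cup\{p_1,\dots,p_n\}$ is almost surely regular for $\lambda^n$-almost every $(p_1,\dots,p_n)$. By uniqueness, two regular configurations which agree before time $t$ have the same forest before time $t$.

\section{Proof of Theorem~\ref{thm:prop}}\label{sec:prop}

\emph{Item 1.} The process is adapted to the filtration of $\omega$, and
\[
\one_{e\in\cF_t}=\sum_{(w,s)\in\omega,\ s\leq t}\one_{w\in\Gamma(A_{s-},e)}.
\]
By Lemma~\ref{lem:exit}, the compensator of this sum is $\int_0^tr_e(s)\,ds$.

Now fix $t$, and let $\xi_M$ consist of $\omega_M$ and all particles with times at most $t$. It drives the forest obtained from $\cF_t$ by applying (F1) to the later particles of $\omega_M$, one at a time. By Theorem~\ref{thm:stab}, these forests converge to $\cF$. So $(\cF_{t+s})_{s\geq0}$ is a measurable function, not depending on $t$, of $\cF_t$ and of the later particles shifted by $-t$ in time. This gives the Markov property.

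\smallskip
\emph{Item 2.} Let $\cF'$ be such a process, with vertex sets $A'_t$. When an edge $e$ appears at time $t$, use independent randomness to sample $w$ from $\mu(\,\cdot\mid\Gamma(A'_{t-},e))$, and record the point $(w,t)$. Also record those points $(w,t)$ of an independent copy of $\omega$ for which $w$ visits $A'_{t-}$ infinitely often.

The recorded points form a point process $\omega'$ with distinct times. The sets $\Gamma(A'_{t-},e)$ partition the trajectories that visit $A'_{t-}$ finitely often, so $\omega'$ has compensator $\mu(dw)\,dt$. An integer-valued random measure with this deterministic compensator is a Poisson process with intensity $\lambda$ \cite[Theorem II.4.8]{JS}. By construction $\omega'$ drives $\cF'$, and Theorem~\ref{thm:stab} concludes.

\smallskip
\emph{Item 3.} By uniqueness, $\omega\mapsto\cF$ commutes with the translations of $\cH$. This gives invariance. Take two events that depend only on the sites of a finite set $K$ and their parents, up to time $T$. Translate the second event by $z\in\cH$, and let $M$ be the largest integer smaller than $\|z\|/2$. Outside an event of probability $O(1/\|z\|)$, the two events agree with events determined by the sources in $\cH_M$ and in $z+\cH_M$ respectively. These are independent, so the covariance is $O(1/\|z\|)$. Mixing for general events follows by approximation.

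\smallskip
\emph{Item 4.} For each particle with time at most $t$, send unit mass from its source to the root of the site it adds. The origin sends mass $t$ on average. By translation invariance it receives mass $t$ on average. \qed

\medskip
When $d=2$, the process of \cite{PYZ} is the limit of aggregates grown from $\cH_M$, with the rest of $\cH$ absorbing. By Lemma~\ref{lem:exit}, such an aggregate is obtained by discarding, as time goes on, the particles that would attach directly to $\cH\setminus\cH_M$. No particle of $\omega_M$ is discarded. By Theorem~\ref{thm:stab}, the limit is $\cF$.

\section{Proof of Theorem~\ref{thm:finite}}\label{sec:finite}

Let $\rho$ be the probability that the tree of the origin in $\cF_\infty$ is infinite. We assume $\rho>0$ and seek a contradiction. Fix an integer $R$ with $\rho R^{d-1}\geq2$. For $\ell\geq1$, consider the flat cube
\[
B=B_\ell:=\{\ell\}\times\llbracket1,R\rrbracket^{d-1}.
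\]
Let $s_m\in(0,\infty]$ be the first time at which $B$ contains two sites, in distinct trees, with at least $m$ descendants each.

A particle $(w,t)$ \emph{enters} $B$ if $w$ visits $B$ after its last visit to $A_{t-}$. A particle that adds a site of $B$ enters $B$. Let $Z$ be the number of particles that enter $B$ at times $t$ with $A_{t-}\cap B\neq\emptyset$.

An \emph{$M$-fork} is a site with two children that have at least $M$ descendants each in $\cF_\infty$.

\subsection{Three lemmas and a grafting estimate}

\begin{lemma}\label{lem:two}
For every $\ell\geq1$, $\PP(s_m<\infty\text{ for all }m)\geq R^{1-d}$.
\end{lemma}

\begin{lemma}\label{lem:enter}
For every $\ell\geq1$, $\EE Z\leq(2d)^{dR}R^{d-1}$.
\end{lemma}

\begin{lemma}\label{lem:fork}
For every integer $M\geq1$,
\[
\limsup_{H\to\infty}\frac1H\sum_{\ell=1}^H\PP\big((\ell,0,\dots,0)\text{ is an $M$-fork}\big)\leq\frac1M.
\]
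\end{lemma}

For $m\geq1$, let $V$ be the set of sites of positive height within distance $m+1$ of $B$. Let $\Fork_\ell(m,M)$ be the event that $V$ contains an $M$-fork. Let $\Gap_\ell(m,n,M,N)$ be the event that
\begin{itemize}
\item $s_N<\infty$, and no particle enters $B$ during $(s_m,s_N]$;
\item at time $s_N$, no site of $V$ has a number of descendants in $(n,2M]$.
\end{itemize}
Set $q(m,n):=(m+1)(1+2dn)+dRn$.

\begin{proposition}[Grafting]\label{prop:graft}
For all $m,n\geq1$ and $\varepsilon>0$ there is $C=C(d,R,m,n,\varepsilon)$ such that, for all $\ell\geq1$, $M\geq q(m,n)$ and $N>2M$,
\[
\PP\big(\Gap_\ell(m,n,M,N)\big)\leq\varepsilon+C\,\PP\big(\Fork_\ell(m,M)\big).
\]
\end{proposition}

It is essential that $C$ does not depend on $\ell$, $M$ or $N$. We first deduce the theorem, and prove these four statements afterwards.

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Put $\alpha:=R^{1-d}/3$. By Lemma~\ref{lem:enter} there is an integer $\nu$ with $\PP(Z>\nu)\leq\alpha$ for all $\ell$.

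We define scales recursively, starting from $m_0:=1$. Given $m_i$ with $0\leq i\leq\nu$, let $v_i:=(R+2m_i+2)^d$, which bounds $|V|$ for $m=m_i$, and let $n_{i,0}:=1$. Given $n_{i,j}$ with $0\leq j\leq v_i$, put $\varepsilon_{ij}:=2^{-i-j-3}\alpha$. Let $C_{ij}$ be the constant of Proposition~\ref{prop:graft} for $(m_i,n_{i,j},\varepsilon_{ij})$. Choose an integer $M_{ij}\geq q(m_i,n_{i,j})$ with $C_{ij}v_i/M_{ij}\leq\varepsilon_{ij}$, and set $n_{i,j+1}:=2M_{ij}$. Finally, set $m_{i+1}:=m_i+n_{i,v_i+1}$.

Suppose that all the $s_m$ are finite and $Z\leq\nu$. Then no particle enters $B$ during one of the $\nu+1$ disjoint intervals $(s_{m_i},s_{m_{i+1}}]$. For this $i$, look at the numbers of descendants of the sites of $V$ at time $s_{m_{i+1}}$. They miss one of the $v_i+1$ disjoint intervals $(n_{i,j},n_{i,j+1}]$. So one of the events $\Gap_\ell(m_i,n_{i,j},M_{ij},m_{i+1})$ occurs. Lemma~\ref{lem:two} and Proposition~\ref{prop:graft} give
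\[
3\alpha\leq\alpha+\sum_{i,j}\Big(\varepsilon_{ij}+C_{ij}\,\PP\big(\Fork_\ell(m_i,M_{ij})\big)\Big).
\]
The sum has finitely many terms. Average over $1\leq\ell\leq H$ and let $H\to\infty$. By Lemma~\ref{lem:fork} and translation invariance, the average of $\PP(\Fork_\ell(m_i,M_{ij}))$ has upper limit at most $v_i/M_{ij}$. Therefore
\[
3\alpha\leq\alpha+2\sum_{i,j}\varepsilon_{ij}\leq2\alpha,
\]
which is absurd. So $\rho=0$, and translation invariance finishes the proof.
\end{proof}

\subsection{Proofs of the lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
Send unit mass from each occupied site of height $\ell$ to its root. This shows that the expected number of sites of height $\ell$ in a given tree is at most $1$. So almost surely every tree has finitely many sites at each height. An infinite tree contains an infinite ray from its root, and this ray must therefore reach every height.

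In each infinite tree, mark the lexicographically first site of height $\ell$ that has infinitely many descendants. By the same transport argument, a given site of height $\ell$ is marked with probability $\rho$. The number $X$ of marked sites in $B$ thus satisfies
\[
2\leq\EE X\leq1+R^{d-1}\,\PP(X\geq2).
\]
If $X\geq2$, all the $s_m$ are finite.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:enter}]
Suppose that $A=A_{t-}$ meets $B$. The particle $(w,t)$ enters $B$ exactly when the last visit of $w$ to $A\cup B$ is at a site $x\in B\setminus A$. Apply Lemma~\ref{lem:exit} to $A\cup B$. With conditional probability at least $(2d)^{-dR}$, the particle then follows a given shortest path in $B$ from $x$ to $A\cap B$. In that case it adds a site of $B$.

So the rate of entering $B$ is at most $(2d)^{dR}$ times the rate of adding a site of $B$. Integrate over time and take expectations. At most $R^{d-1}$ sites of $B$ are ever added.
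\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fork}]
Call a site \emph{heavy} if it has at least $M$ descendants in $\cF_\infty$. Consider the finite forest induced on the heavy sites of $\llbracket1,H\rrbracket^d$. It has no more vertices with two or more children than vertices with no child.

Apart from $O(H^{d-1})$ sites on the boundary of the cube, every $M$-fork in the cube is a vertex of the first kind, and every vertex of the second kind is a heavy site with no heavy child at all. Heavy sites with no heavy child have pairwise disjoint sets of descendants. Each of them has at least $M$ descendants within distance $M$.

So the cube contains at most $(H+2M)^d/M+O(H^{d-1})$ $M$-forks. Take expectations, divide by $H^d$ and use translation invariance.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:graft}}

Write $\Gap$ and $\Fork$ for the two events, and $\tau(y)$ for the time at which $y$ is added. Let $U$ be the set of sites of positive height within distance $m+n+1$ of $B$.

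\medskip\noindent\textbf{Step 1: bounds on integrated rates.}
For $e=(x,y)$, let $\Gamma^B_t(e):=\Gamma(A_{t-}\cup B,e)$ if $x\in A_{t-}$, and $\Gamma^B_t(e):=\emptyset$ otherwise. A particle $(w,t)$ creates $e$ without entering $B$ exactly when $w\in\Gamma_t^B(e)$. Put
\[
r_e^B(t):=\mu(\Gamma^B_t(e)),\qquad\Lambda_e:=\int_0^\infty r_e(t)\,dt,\qquad\Lambda_e^B:=\int_0^\infty r^B_e(t)\,dt.
\]
Both rates vanish outside $(\tau(x),\tau(y)]$. By the Mecke formula, $\EE\Lambda_e=\PP(e\in\cF_\infty)\leq1$. Similarly, for $L\geq1$,
\[
\PP\big(e\text{ is created without entering }B,\ \Lambda_e^B\leq L^{-1}\big)=\EE\int_0^\infty r_e^B(t)\,\one\Big\{\int_0^tr_e^B\leq L^{-1}\Big\}dt\leq L^{-1}.
\]
So we can choose $L=L(d,R,m,n,\varepsilon)$ such that the following event $\mathcal R$ has probability at least $1-\varepsilon$. Every edge $e=(x,y)$ with $y\in U$ has $\Lambda_e\leq L$, and it has $\Lambda^B_e>L^{-1}$ if it is created without entering $B$.

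It now suffices to bound $\PP(\Gap\cap\mathcal R\setminus\Fork)$ by $C\,\PP(\Fork)$.

\medskip\noindent\textbf{Step 2: choosing the graft.}
Work on $\Gap\cap\mathcal R\setminus\Fork$. In Steps 2 and 3, children and descendants are taken at time $s_N$ unless stated otherwise, and ties are broken by a fixed rule.

Call a site \emph{big} if it has more than $2M$ descendants, and \emph{small} if it is vacant or has at most $n$ descendants. Every site of $V$ is big or small. Let $x$ be a big site within distance $m$ of $B$. Its children lie in $V$. One of them is big because $2M\geq1+2dn$, and only one is big because $x$ is not an $M$-fork.

Since $N>2M$, the cube $B$ contains two big sites in distinct trees. Follow a shortest path in $B$ between them. Along it we find big sites $a$ and $b$ in distinct trees such that the set $\beta$ of path sites strictly between them, possibly empty, consists of small sites.

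No site of $B$ is added during $(s_m,s_N]$, so $a,b\in A_{s_m}$. By the definition of $s_m$, one of them had at most $m$ descendants at time $s_m$. We name the sites so that this one is $b$.

Let $x_0:=b$, and let $x_{i+1}$ be the big child of $x_i$ for $0\leq i\leq m$. Since $x_0,\dots,x_m$ are $m+1$ descendants of $b$,
\begin{equation}\label{eq:window}
s_m<\tau(x_m)<\tau(x_{m+1})\leq s_N.
\end{equation}
In particular, $e_*:=(x_m,x_{m+1})$ is created without entering $B$, so $\Lambda^B_{e_*}>L^{-1}$. Let
\[
\gamma=(\gamma_0,\dots,\gamma_{k+1}):=(a,\ \beta,\ x_0,\dots,x_m,\ x_{m+1}),
\]
with $\beta$ listed from $a$ to $b$. This is a self-avoiding nearest-neighbor path in $V$, and $k\leq dR+m+1$.

Let $\Delta$ consist of $x_0,\dots,x_m$, the descendants of their small children, and the descendants of the occupied sites of $\beta$. The following properties are immediate.
\begin{itemize}
\item[(D1)] $\Delta\subset U$ and $|\Delta|\leq q(m,n)\leq M$.
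\item[(D2)] The only big sites of $\Delta$ are $x_0,\dots,x_m$. In particular $a\notin\Delta$.
\item[(D3)] Every child of a site of $\Delta$ is in $\Delta$, except $x_{m+1}$.
\item[(D4)] Each of $\gamma_1,\dots,\gamma_k$ is in $\Delta$ or is vacant at time $s_N$.
\end{itemize}

\medskip\noindent\textbf{Step 3: performing the graft.}
Let $\Sigma$ be the set of all pairs $(w,t)$ such that $w\in\Gamma_t^B(e_*)$, $t<\tau(x_{m+1})$, and the $k$ steps of $w$ before its last exit from $A_{t-}\cup B$, read backwards from $\gamma_k=x_m$, go through $\gamma_{k-1},\dots,\gamma_0$. All these pairs have $t>\tau(x_m)$. By Lemma~\ref{lem:exit},
\begin{equation}\label{eq:sigma}
\lambda(\Sigma)=(2d)^{-k}\Lambda_{e_*}^B\geq c_*:=(2d)^{-k}L^{-1}.
\end{equation}
Delete the particles that add the sites of $\Delta$, and insert any $k$ points of $\Sigma$.

\smallskip\noindent\emph{Claim. If the new configuration is regular, then up to time $s_N$ every retained particle creates the same edge as before, and the $i$-th inserted particle in time order creates $(\gamma_{i-1},\gamma_i)$. Moreover, $a$ is an $M$-fork of the new forest.}

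\smallskip
By uniqueness, it is enough to check (F1) and (F2) for this assignment. Its occupied set before time $t\leq s_N$ is
\[
A'_{t-}=(A_{t-}\setminus\Delta)\cup\{\gamma_1,\dots,\gamma_{i(t)}\},
\]
where $i(t)$ is the number of inserted particles before $t$. Hence $A'_{t-}\subset A_{t-}$ for $t\leq\tau(x_m)$, and $A'_{t-}\subset A_{t-}\cup B$ for $t>\tau(x_m)$.

Take a retained particle $(w,t)$ which used to create $(x,y)$. After its last exit from $A_{t-}$, the trajectory avoids $A_{t-}$. If $t>\tau(x_m)$, it also avoids $B$, by \eqref{eq:window} and the definition of $\Gap$. So it avoids $A'_{t-}$. By (D3), we have $x\notin\Delta$ unless $y=x_{m+1}$. In that case $x=\gamma_k$ and $i(t)=k$. Thus $x\in A'_{t-}$ in all cases, and the particle creates $(x,y)$.

Now take the $i$-th inserted particle $(w,t)$. Coming from infinity, it avoids $A_{t-}\cup B\supset A'_{t-}$ up to and including its arrival at $x_{m+1}$ through which it takes $e_*$. It then walks along $\gamma_k,\dots,\gamma_0$. By (D4), the sites $\gamma_k,\dots,\gamma_i$ are not in $A'_{t-}$. The site $\gamma_{i-1}$ is in $A'_{t-}$; for $i=1$ this holds because $a\in A_{s_m}\setminus\Delta$. So the particle creates $(\gamma_{i-1},\gamma_i)$. This proves (F1).

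By (D3), a retained site either keeps its whole ancestral line, or keeps it as far as $x_{m+1}$ and then follows $\gamma$ to $a$. The site $a$ keeps its line, because it is not in the tree of $x_{m+1}$. This proves (F2).

Finally, let $a'$ be the big child of $a$ in the original forest. It is big and lies in the tree of $a$, so $a'\notin\Delta$ and $a'\neq\gamma_1$. By (D1) and (D3), both $a'$ and $x_{m+1}$ keep at least $2M-|\Delta|\geq M$ descendants. So the children $a'$ and $\gamma_1$ make $a$ an $M$-fork. The Claim is proved.

\medskip\noindent\textbf{Step 4: the cost of the graft.}
The \emph{plan} $\pi$ consists of $\gamma$ and the list $e_1,\dots,e_g$ of the edges leading to the sites of $\Delta$, in order of creation. Here $g\leq q(m,n)$. The number of possible plans is bounded in terms of $d,R,m,n$. Fix a plan, and let $G_\pi$ be the part of $\Gap\cap\mathcal R\setminus\Fork$ on which it is chosen.

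For $p=(p_1,\dots,p_g)$ and $p'=(p'_1,\dots,p'_k)$, define two conditions.
\begin{itemize}
\item $\mathcal A(\omega,p)$: we have $\omega\cup p\in G_\pi$, and $p_i$ creates $e_i$ in the forest of $\omega\cup p$ for every $i$.
\item $\mathcal A'(\omega,p')$: we have $\omega\cup p'\in\Fork$, and the points of $p'$ create the edges $(\gamma_{i-1},\gamma_i)$, $1\leq i\leq k$, in some order, in the forest of $\omega\cup p'$.
\end{itemize}
The Mecke formula gives
\begin{equation}\label{eq:mecke}
\PP(G_\pi)=\EE\int\one_{\mathcal A(\omega,p)}\,\lambda^g(dp),\qquad\EE\int\one_{\mathcal A'(\omega,p')}\,\lambda^k(dp')\leq k!\,\PP(\Fork).
\end{equation}
By the Claim and \eqref{eq:sigma}, for almost every $(\omega,p)$ satisfying $\mathcal A$,
\begin{equation}\label{eq:insert}
\int\one_{\mathcal A'(\omega,p')}\,\lambda^k(dp')\geq c_*^k.
\end{equation}
The left side of \eqref{eq:insert} does not depend on $p$.

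We next show that, almost surely,
\begin{equation}\label{eq:delete}
\int\one_{\mathcal A(\omega,p)}\,\lambda^g(dp)\leq L^g.
\end{equation}
Under $\mathcal A$, the particles $p_i=(w_i,t_i)$ have increasing times. So before time $t_i$, the forest of $\omega\cup p$ equals that of $\omega\cup\{p_1,\dots,p_{i-1}\}$. In terms of the latter forest, $\mathcal A$ and $\mathcal R$ force
\[
w_i\in\Gamma(A_{t_i-},e_i)\qquad\text{and}\qquad\int_0^{t_i}r_{e_i}(t)\,dt\leq L.
\]
For fixed $\omega,p_1,\dots,p_{i-1}$, the set of such $p_i$ has $\lambda$-measure
\[
\int_0^\infty r_{e_i}(t)\,\one\Big\{\int_0^tr_{e_i}\leq L\Big\}dt\leq L.
\]
Integrating over $p_g,\dots,p_1$ in this order proves \eqref{eq:delete}.

Combining \eqref{eq:mecke}, \eqref{eq:insert} and \eqref{eq:delete}, we get
\[
\PP(G_\pi)\leq c_*^{-k}\,\EE\Big[\int\one_{\mathcal A(\omega,p)}\,\lambda^g(dp)\int\one_{\mathcal A'(\omega,p')}\,\lambda^k(dp')\Big]\leq c_*^{-k}L^g\,k!\,\PP(\Fork).
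\]
Summing over the plans proves the proposition. \qed

\appendix
\section{Appendix: random walk computations}

Let $G$ be the Green function of simple random walk killed on $\cH$. The height of the walk moves up and down with probability $1/(2d)$ each. Hence, for $j\geq1$,
\begin{equation}\label{eq:green}
\sum_{y':\,h(y')=j}G(y,y')=2d\,\min(h(y),j).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
We first show that the walk from $y$ reaches horizontal distance $r$ before hitting $\cH$ with probability at most $(d+1)h(y)/r$. We may assume that $r>h(y)$ is an integer. Let $\sigma$ be the first time at which the height is $0$ or $r$. The height at time $\sigma$ is $r$ with probability $h(y)/r$, and $\EE\sigma\leq d\,h(y)\,r$. By the maximal inequality, the horizontal displacement reaches $r$ by time $\sigma$ with probability at most $\EE\sigma/r^2$. This gives the bound.

By the strong Markov property and \eqref{eq:green}, the sum of $G(y,y')$ over the sites $y'$ of height $j$ at horizontal distance at least $r$ from $y$ is at most $Cj\min(1,h(y)/r)$.

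Next, \eqref{eq:path} shows that the expected number of pairs of indices $i'\leq i$ with $w(i')=y'$ and $w(i)=y$, under $\mu$, is $2d\,h(y)\,G(y,y')$. Since $G$ is symmetric,
\[
\mu(w\text{ visits }y\text{ and }y')\leq2d\,\big(h(y)+h(y')\big)\,G(y,y').
\]

Put $b:=2^{k+k'}$. The sites of $Q$ and $Q'$ have heights at most $2b$ and lie within horizontal distance $3b$ of their anchors. If $r>12b$ and the anchors are at distance at least $r$, these sites are therefore at horizontal distance at least $r/2$ from each other. Also $|Q|\leq Cb^d$, and each site lies in at most $5^{d-1}$ boxes $Q'$. For every $r\geq0$, the sum in the lemma is thus at most
\[
Cb^d\cdot b\cdot\sum_{j\leq2b}j\cdot\min(1,b/r)\leq\frac{Cb^{d+4}}{1+r}.\qedhere
\]
\end{proof}

\paragraph{The stationary harmonic measure.}
Let $\cH\subset A$, $x\in A$ and $y\notin A$, with $x$ and $y$ adjacent. In \cite{PZ,PYZ}, the measure of the edge $(x,y)$ is the limit as $N\to\infty$ of
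\[
S_N:=\sum_{z\notin A,\ h(z)=N}\PP_z(\text{simple random walk first hits $A$ by a step from $y$ to $x$}).
\]
Let $\sigma_N$ and $\sigma_A$ be the hitting times of height $N$ and of $A$. Reversing the paths and passing to the conditioned walk gives
\[
S_N=\frac{h(y)}{2dN}\,\hat E_y\big[\text{number of visits to height $N$ before }\sigma_A\big].
\]
By \eqref{eq:green}, the conditioned walk makes on average at most $2dN$ visits to height $N$, with equality if it starts at that height. For $N\geq h(y)$, it follows that
\[
\hat P_y(\sigma_A=\infty)\leq S_N/h(y)\leq\hat P_y(\sigma_N<\sigma_A).
\]
The right side tends to the left side, so $S_N\to u_A(y)$.

\end{document}
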